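# Maximal displacement of a branching Brownian motion in a random medium

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a branching Brownian motion on the line whose branching rate is an i.i.d. function of space, and the associated F-KPP equation. Under the usual velocity condition, we identify the logarithmic correction of the front. Bramson's constant $3/2$ is replaced by a strictly larger one, given by the exponent of a Brownian motion above a random wall. When the condition strictly fails and the largest rate is an isolated atom, the correction is no longer logarithmic. The maximal displacement then lags behind its first moment prediction by a distance of order $t/\log^3 t$, and fluctuates on that scale.

## 1 Introduction

In a branching Brownian motion with unit branching rate, the rightmost particle at time $t$ is near $\sqrt2\,t-\frac{3}{2\sqrt2}\log t$, as proved by Bramson [Bra78]. One third of this correction is visible in the mean number of particles. The rest is the price of a ballot condition: the ancestors of the rightmost particle cannot run ahead of the population.

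The correction is sensitive to the environment. For a reproduction law that changes with time, Fang and Zeitouni [FZ12] found a phase transition. Mallein [Mal15] treated any finite number of interfaces. There, the best path solves an optimization problem with one constraint per interface, the Lagrange multipliers are non-decreasing, and the correction is a sum of ballot and local limit costs. Mallein and Miłoś [MM19] computed the correction for an environment that is i.i.d. in time.

When the rate depends on space, the speed goes back to Gärtner and Freidlin [GF79]. In periodic media the constant $3/2$ persists [HNRR16, LTZ22]. Random media were studied by Černý and Drewitz [CD20] on the lattice, and by Drewitz and Schmitz [DS22] on the line. Under a velocity condition, they proved that the front has Gaussian fluctuations of order $\sqrt t$ and lies within $O(\log t)$ of the front of the linearized equation. They left open whether the lag is really logarithmic.

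Tightness of the recentred maximum was later obtained in [CDO, Kri24, CDa26]. The closest of these works to ours is that of Kriechbaum [Kri24], whose centring involves a quenched barrier probability. To our knowledge, the constant of the logarithmic correction has not been identified, and no second order term is known when the velocity condition fails.

In this article, we address both questions by applying the scheme of [Mal15] with space and time exchanged. Levels play the role of generations, and passage times that of displacements. Tilted passage times were used for this model in [CD20, DS22, Kri24]. The form of our logarithmic constant, and the plan of Section 4, come from [MM19]. The description of traps through principal eigenvalues is classical, see [Szn98].

Throughout, $c$ and $C$ denote positive constants whose values may vary. The symbols $o_P$ and $O_P$ refer to the joint law of the medium and the particles, as $t\to\infty$.

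### 1.1 Definition of the model and notation

Let $(\xi_k,k\in\mathbb Z)$ be i.i.d. under $\mathbf P$. We assume that the support of their law has minimum $a>0$ and maximum $b\in(a,\infty)$, and we set $\xi(x)=\xi_{\lceil x\rceil}$. Given $\xi$, particles move as independent Brownian motions, and a particle at $x$ splits in two at rate $\xi(x)$. We write $\mathbb P_x$ for the law of this process started from $x$, and $M_t$ for its maximal position at time $t$. Let
$$p_t(x,y)=\mathbb P_x(M_t\ge y),\qquad w_t(x,y)=\mathbb E_x\big[\#\{\text{particles in }[y,\infty)\text{ at time }t\}\big].$$
The first moment prediction for $M_t$ is $\bar m_t=\sup\{y:w_t(0,y)\ge1/2\}$.

By McKean's representation, $(t,x)\mapsto p_t(x,0)$ solves the F-KPP equation
$$\partial_tp=\tfrac12\partial_x^2p+\xi(x)\,p(1-p),\qquad p_0=\mathbf 1_{[0,\infty)}.$$
The function $w_t(x,0)$ solves its linearization, the parabolic Anderson model. The distances travelled by their fronts are
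$$f_t=\sup\{x:p_t(-x,0)\ge1/2\},\qquad \bar f_t=\sup\{x:w_t(-x,0)\ge1/2\}.$$

We write $P_x$ for the law of a Brownian motion $B$ started from $x$, and $H_y$ for the hitting time of $y$ by a path. We abbreviate $\int_0^T\xi(B_s)ds$ to $\int_0^T\xi$.

### 1.2 Assumptions and main results

#### 1.2.1 The optimization problem

For $\theta\ge b$, the strong Markov property yields a function $Q_\theta$, with $Q_\theta(0)=0$, such that
$$E_x\Big[e^{\int_0^{H_y}(\xi-\theta)}\Big]=e^{-(Q_\theta(y)-Q_\theta(x))},\qquad x\le y.$$
Its derivative $q_\theta$ satisfies
$$q_\theta'+q_\theta^2=2(\theta-\xi),\qquad \sqrt{2(\theta-b)}\le q_\theta\le\sqrt{2(\theta-a)}.\tag{1.1}$$
The function $\lambda(\theta)=\mathbf E\,Q_\theta(1)$ is increasing and strictly concave, and it is smooth on $(b,\infty)$. We set
$$\frac1v=\max_{\theta\ge b}\frac{\lambda(\theta)}\theta,\qquad \kappa=\lambda(b)-b\lambda'(b),$$
where $\lambda'(b)$ is the right derivative.

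If $\kappa<0$, the maximum is attained at a unique $\theta_*>b$, and $\lambda(\theta_*)=\theta_*\lambda'(\theta_*)$. This is the velocity condition $v>1/\lambda'(b)$ of [CD20, DS22]. If $\kappa>0$, then $v=b/\lambda(b)$. Both cases occur, see Remark 5.6.

#### 1.2.2 Heuristics for the maximal displacement

Let $\Lambda_x$ be the principal Dirichlet eigenvalue of $\frac12\partial^2+\xi$ on $(0,x)$. It increases to $b$ as $x\to\infty$. As in [Mal15], the best path is described by a non-decreasing multiplier $\theta(x)$. Here we also need $\theta(x)\ge\Lambda_x$, since otherwise the Laplace transform of the passage times is infinite.

If $\kappa<0$, this extra constraint is idle and the multiplier is $\theta_*$. The correction is made of two ballot costs and one local limit cost.

If $\kappa>0$, the constraint binds and $\theta(x)=\Lambda_x$. Each record trap, that is, each record stretch of high branching rate, acts as an interface. The population grows inside it until one particle can reach the next one. The first moment ignores the order of these events and uses the best trap for the whole journey.

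#### 1.2.3 The asymptotics of the maximal displacement

We recall the exponent of a Brownian motion above a random wall.

**Theorem A** (Mallein–Miłoś [MM18]). *Let $B,\omega$ be independent standard Brownian motions. There is an even function $\gamma$ such that, for $\beta\in\mathbb R$, $x>0$ and $0\le a_1<a_2\le\infty$, almost surely as $T\to\infty$,*
$$P\Big(x+B_s\ge\beta\omega_s\ \ \forall s\le T,\ \ \tfrac{B_T-\beta\omega_T}{\sqrt T}\in(a_1,a_2)\,\Big|\,\omega\Big)=T^{-\gamma(\beta)+o(1)}.$$
*Moreover, $\gamma(\beta)>\gamma(0)=1/2$ for $\beta\ne0$.*

When $\kappa<0$, we set
$$\sigma^2=-\theta_*^2\lambda''(\theta_*),\qquad \varsigma^2=\lim_{n\to\infty}\frac1n\mathbf{Var}\big[\theta\,\partial_\theta Q_\theta(n)-Q_\theta(n)\big]_{\theta=\theta_*},\qquad \gamma=\gamma(\varsigma/\sigma).$$

**Theorem 1.1.** *Assume $\kappa<0$. Then $\varsigma>0$, hence $\gamma>1/2$. Let $x_t$ solve $Q_{\theta_*}(x_t)=\theta_*t$. We have*
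$$M_t=x_t-\frac{2\gamma+1/2}{\lambda(\theta_*)}\log t+o_P(\log t),\qquad \bar m_t=x_t-\frac{1/2}{\lambda(\theta_*)}\log t+o_P(\log t).$$
*The same expansions hold for $f_t$ and $\bar f_t$, with $x_t$ now solving $-Q_{\theta_*}(-x_t)=\theta_*t$. In particular, $(\bar m_t-M_t)/\log t$ and $(\bar f_t-f_t)/\log t$ converge in probability to $2\gamma/\lambda(\theta_*)$.*

For the second regime, we assume that the largest rate is an isolated atom:
$$\rho:=\mathbf P(\xi_1=b)>0,\qquad \mathbf P(b-\delta<\xi_1<b)=0\ \text{ for some }\delta>0.\tag{1.2}$$

**Theorem 1.2.** *Assume $\kappa>0$ and (1.2). Then*
$$M_t=vt-\frac{v\kappa}{b^2}\int_1^{vt}(b-\Lambda_x)\,dx+o_P\Big(\frac t{\log^3t}\Big),\qquad \bar m_t=vt-\frac{v\kappa}{b^2}\,vt\,(b-\Lambda_{vt})+o_P\Big(\frac t{\log^3t}\Big).$$
*Consequently, with $c_*=\pi^2v^2\kappa(\log\rho)^2/(2b^2)$:*

1. *$M_t=vt-c_*t/\log^2t+O_P(t/\log^3t)$;*
2. *$(\bar m_t-M_t)\log^3t/t$ is tight in $(0,\infty)$ as $t\to\infty$;*
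3. *no deterministic $c_t$ satisfies $M_t=c_t+o_P(t/\log^3t)$.*

Thus both the logarithmic bound and the central limit theorem are false without the velocity condition. We do not treat the critical case $\kappa=0$, nor the case $\kappa>0$ without (1.2).

Section 2 gives moment estimates along first passage lines, and Section 3 the random walk estimates. Theorem 1.1 is proved in Section 4 and Theorem 1.2 in Section 5. The technical proofs are in the two appendices.

## 2 Spinal decomposition along first passage lines

Fix $\theta\ge b$ and write $Q=Q_\theta$. Let $\mathcal L_y$ be the set of particles stopped when their ancestral line first hits $y$. Let $\tau_y$ be the first time a particle hits $y$.

The spine is the diffusion with generator $\frac12\partial^2+q_\theta\partial$, whose law we denote by $P_x^\theta$. It is the Doob transform of $P_x$ by $e^{Q}$. The classical many-to-one formula gives, for $x\le y$ and any non-negative functional $F$ of the stopped path,
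$$\mathbb E_x\sum_{u\in\mathcal L_y}F(u)=E_x\Big[e^{\int_0^{H_y}\xi}F\Big]=E_x^\theta\Big[e^{\theta H_y-Q(y)+Q(x)}F\Big].\tag{2.1}$$
Similarly, $w_t(x,y)=E_x[e^{\int_0^t\xi};B_t\ge y]$.

For any path and integer $k$, we set $V_k=\theta H_k-Q(k)$. Under $P_x^\theta$, the increments of $V$ are independent.

**Lemma 2.1.** *Let $A$ be an event depending on $V_1,\dots,V_n$, on which $V_n\in[z-h,z]$. Let $\pi_k$ and $\Gamma$ be constants such that $P_0^\theta(A\mid V_1,\dots,V_{k+1})\le\pi_k$, and $\sum_{k=0}^{n-1}\pi_ke^{z-V_k}\le\Gamma$ on $A$. Then*
$$\mathbb P_0(\text{some }u\in\mathcal L_n\text{ satisfies }A)\ge\frac{e^{z-h}P_0^\theta(A)}{1+C\Gamma}.$$

*Proof.* Let $Z$ count these particles. By (2.1), $\mathbb E_0Z\ge e^{z-h}P_0^\theta(A)$. Decomposing pairs according to their branching time gives
$$\mathbb E_0[Z(Z-1)]=E_0^\theta\Big[e^{V_n}\mathbf 1_A\int_0^{H_n}2\xi(B_s)\Phi_s\,ds\Big].$$
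Here $\Phi_s=e^{-\theta s+Q(B_s)}E_0^\theta[e^{V_n}\mathbf 1_A\mid\mathcal F_s]$ is the mean contribution of a particle born from the spine at time $s$.

For $s\in[H_k,H_{k+1})$ we have $Q(B_s)\le Q(k)+C$, so $\Phi_s\le C\pi_ke^{z-V_k}e^{-\theta(s-H_k)}$. The integral is therefore at most $C\Gamma$ on $A$. Hence $\mathbb E_0Z^2\le(1+C\Gamma)\mathbb E_0Z$, and we conclude by the Cauchy–Schwarz inequality. ∎

The next lemma turns a small probability into a large one.

**Lemma 2.2.** *There is a deterministic function $\epsilon_0(s)$, tending to $0$ as $s\to\infty$, with the following property. If $\mathbb P_0(\tau_n\le T)\ge e^{-as/4}$, then $p_t(0,n)\ge1-\epsilon_0(s)$ for all $t\ge T+2s+1$.*

*Proof.* By thinning, the process contains a branching Brownian motion with constant rate $a$. With probability tending to $1$, the latter has at least $e^{as/2}$ particles in $[-1,1]$ at time $s$.

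Independently, each of them hits $0$ within one unit of time with probability at least $c$, and then starts a copy of the process. So $\tau_n\le T+s+1$ with probability tending to $1$.

Finally, a process of rate $a$ started from $n$ has a particle in $[n,\infty)$ at a given time larger than $s$ with probability tending to $1$. ∎

## 3 Some random walk estimates

In Sections 3 and 4, we assume $\kappa<0$ and take $\theta=\theta_*$. Given $\xi$, let $(X_j,j\in\mathbb Z)$ be independent, where $X_j$ has the law of $V_j-V_{j-1}$ for the spine. We write $P$ for their law, and $\zeta_j=EX_j$.

**Lemma 3.1.** *Uniformly in the medium, $Ee^{c|X_j|}\le C$ and $\operatorname{Var}X_j\ge c$. The stationary sequences $\zeta_j$ and $\operatorname{Var}X_j$ are bounded, depend only on $(\xi_i,i\le j)$, and change by at most $Ce^{-cl}$ when $(\xi_i,i\le j-l)$ is modified. Moreover, $\mathbf E\zeta_j=0$, $\mathbf E\operatorname{Var}X_j=\sigma^2$ and $0<\varsigma<\infty$.*

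Let $S$ be a sum of $l$ consecutive $X_j$. The Berry–Esseen theorem gives
$$\sup_yP(S\in[y,y+h])\le C(1+h)\,l^{-1/2}.\tag{3.1}$$
It also shows that for each $K$ there are $h,c>0$ such that, for large $l$,
$$\inf_{|y|\le K\sqrt l}P(S-ES\in[y,y+h])\ge c\,l^{-1/2}.\tag{3.2}$$

The *forward walk* at $x\in\mathbb Z$ is $U_k=X_{x+1}+\dots+X_{x+k}$. The *backward walk* at $x$ is $U_k=-(X_x+\dots+X_{x-k+1})$.

Given a large integer $N$, let $m=\lfloor\sqrt{\log N}\rfloor^{40}$. Given also $\epsilon,K>0$, we define the events
$$\mathcal U=\{U_k-U_m\ge-m^2,\ m\le k\le N\},$$
$$\mathcal W=\Big\{\min_{k\le m}U_k\ge-\epsilon\log N,\ \ U_m\le\frac{m^2}2,\ \ \min_{m\le k\le N}U_k\ge\log^2N,\ \ \frac{U_N}{\sqrt N}\in[K,K+3]\Big\}.$$
Note that $\mathcal W\subset\mathcal U$. We say that the walk is *regular* if
$$P(\mathcal U)\le N^{-\gamma+\epsilon}\quad\text{and}\quad P(\mathcal W)\ge N^{-\gamma-\epsilon}.$$
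This is a property of the medium.

**Lemma 3.2.** *For fixed $\epsilon$ and $K$, the forward and backward walks at $0$ are regular with $\mathbf P$-probability tending to $1$ as $N\to\infty$.*

Both lemmas are proved in Appendix A. We call a probability *negligible* if it is smaller than every power of $1/N$. By Lemma 3.1, $P(U_m>m^2/2)$ is negligible.

## 4 Bounds on the tail of the maximal displacement

Let $\nu=2\gamma+1/2$. Let $\underline q>0$ and $\bar q$ be the two bounds in (1.1), and set $N=\lfloor\theta t/(4\bar q)\rfloor$.

Fix $K_0>0$. An interval $[0,n]$, with $3N\le n\le2\theta t/\underline q$, is *good* if:

- the forward walk at $0$ and the backward walk at $n$ are regular;
- $|\zeta_{j+1}+\dots+\zeta_k|\le K_0\sqrt N$ for all $0\le j\le k\le n$.

We use the same definition for translated intervals.

### 4.1 The case of a good interval

**Proposition 4.1.** *For each $K_0$ there is $K$ such that, for each $\epsilon\in(0,1/2)$, the following hold as $t\to\infty$, uniformly over good intervals $[0,n]$. Write $z_t=\theta t-Q(n)$.*

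*(a) If $z_t\le(\nu-3\epsilon)\log N$, then $\sup_{x\le0}p_t(x,n)\to0$.*

*(b) If $z_t\ge(\nu+C\epsilon)\log N$, then $p_t(0,n)\to1$. Here $C$ does not depend on $K_0$ or $\epsilon$.*

*(c) We have $\sup_{x\le0}w_t(x,n)\le Ce^{z_t}N^{-1/2}$. If $|z_t|\le\sqrt N$, then $w_t(0,n)\ge c(K_0)e^{z_t}N^{-1/2}$.*

*Proof.* Let $\mathcal U,\mathcal W$ refer to the forward walk at $0$. Let $\hat{\mathcal U},\hat{\mathcal W}$ refer to the backward walk $\hat U_k=V_{n-k}-V_n$. We call $(N,n-N]$ the middle block. The event $\mathcal U$, the event $\hat{\mathcal U}$, the increments in the middle block, and the path up to $H_m$ are independent. By (3.1), for any interval $J$,
$$P_x^\theta\big(\mathcal U\cap\hat{\mathcal U}\cap\{V_n\in J\}\,\big|\,\mathcal F_{H_m}\big)\le C(1+|J|)N^{-\nu+2\epsilon}.\tag{4.1}$$

**(a)** Let $z=(\nu-3\epsilon)\log N$. If $M_t\ge n$, then some particle of $\mathcal L_n$ has $V_n\le z$.

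By (2.1), $\mathbb E_x\sum_{\mathcal L_k}e^{-V_k}=e^{Q(x)}\le1$. So the probability that some particle has $V_k<-2\log N$ for some $k\in[0,n]$ is at most $(n+1)N^{-2}$. The mean number of the remaining particles with $V_n\le z$ is at most
$$e^{z+Q(x)}\,P_x^\theta\Big(\min_{0\le k\le n}V_k\ge-2\log N,\ V_n\le z\Big).$$
This is negligible if $x<-\log^2N$.

Otherwise, $V_m\le m^2/2$ and $\hat U_m\le m^2/2$ outside an event of negligible probability. The event above then implies $\mathcal U\cap\hat{\mathcal U}$. By (4.1), the mean is $O(N^{-\epsilon}\log N)$.

**(b)** Let $z=\nu\log N$ and
$$A=\mathcal W\cap\hat{\mathcal W}\cap\{V_n\in[z-h,z]\}\cap\Big\{\min_{N\le k\le n-N}V_k\ge\sqrt N\Big\}.$$
Condition on the increments outside the middle block, on the event $\mathcal W\cap\hat{\mathcal W}$. The condition on $V_n$ requires the sum over the middle block to fall in an interval of length $h$, within $(K_0+4)\sqrt N$ of its mean. By (3.2), this has probability at least $c_1N^{-1/2}$, where $h$ and $c_1$ depend only on $K_0$.

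On this event, $V_N$ and $V_{n-N}$ are both at least $K\sqrt N$. Suppose that, in addition, $V_k<\sqrt N$ for some $k$ in one half of the middle block. Then the centred partial sums in that half, read from its outer end, exceed $(K-K_0-1)\sqrt N$ in absolute value.

Apply Kolmogorov's inequality to that half and (3.1) to the other. The resulting probability is at most $C(1+h)(K-K_0-1)^{-2}N^{-1/2}$. For $K$ large, we obtain
$$P_0^\theta(A)\ge\tfrac12c_1N^{-\nu-2\epsilon}.$$

We now apply Lemma 2.1. On $A$, we have
$$V_k\ge\begin{cases}-\epsilon\log N&\text{if }k<m,\\ \log^2N&\text{if }m\le k\le n-m,\\ z-h-\epsilon\log N&\text{if }k>n-m.\end{cases}$$
By (4.1), we may take $\pi_k=C(1+h)N^{-\nu+2\epsilon}$ for $k<m$. We take $\pi_k=1$ otherwise. Then $\Gamma=N^{4\epsilon}$ is admissible for large $N$, and
$$\mathbb P_0\big(\theta\tau_n\le Q(n)+\nu\log N\big)\ge N^{-7\epsilon}.$$
Lemma 2.2 with $s=28\epsilon a^{-1}\log N$ gives (b).

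**(c)** By the strong Markov property,
$$w_t(x,n)=e^{z_t+Q(x)}E_x^\theta\big[e^{-\theta(t-H_n)}w_{t-H_n}(n,n);\,H_n\le t\big].$$
We have $1/2\le w_s(n,n)\le e^{bs}$ and $\theta>b$. The upper bound follows from (3.1), by summing over unit intervals for $t-H_n$.

For the lower bound, note that $\theta(t-H_n)=z_t-V_n$ and $|E_0^\theta V_n|\le K_0\sqrt N$. By (3.2), $V_n\in[z_t-h,z_t]$ with probability at least $cN^{-1/2}$. ∎

### 4.2 Proof of Theorem 1.1

For $\eta\in\mathbb R$, let $n(\eta)$ be the largest integer $n$ with $Q(n)\le y:=\theta t-\eta\log t$. This level is random, so we first show that the medium seen from it is typical. For any event $G$ on the medium, stationarity and (1.1) give
$$\begin{aligned}\mathbf P(\xi(n(\eta)+\cdot)\notin G)&\le\sum_n\mathbf P\big(\xi(n+\cdot)\notin G,\ Q(n)\in(y-\bar q,y]\big)\\&=\mathbf E\big[\mathbf 1_{G^c}\,\#\{n:-Q(-n)\in(y-\bar q,y]\}\big]\le C\,\mathbf P(G^c).\end{aligned}\tag{4.2}$$

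By Lemma 3.2 and (4.2), both regularity conditions hold for $[0,n(\eta)]$ with probability tending to $1$. By the invariance principle for $\zeta$ (Theorem B in Appendix A), the second condition of goodness holds with probability close to $1$ when $K_0$ is large.

We apply Proposition 4.1, let $t\to\infty$, and then let $K_0\to\infty$. For every $\epsilon>0$, with probability tending to $1$,
$$n(\nu+\epsilon)\le M_t\le n(\nu-\epsilon),\qquad n(\tfrac12+\epsilon)\le\bar m_t\le n(\tfrac12-\epsilon).$$

By the ergodic theorem, $\max_{0\le j\le C\log t}|Q(-j)+\lambda(\theta)j|=o_P(\log t)$. Using (4.2) at $n(0)=x_t+O(1)$, we get
$$n(\eta)=x_t-\frac{\eta}{\lambda(\theta)}\log t+o_P(\log t),\qquad\eta\ge0.$$
This proves the expansions of $M_t$ and $\bar m_t$.

For $f_t$ and $\bar f_t$, let $n(\eta)$ be the largest integer $n$ with $-Q(-n)\le y$, and use the intervals $[-n(\eta),0]$. The same computation as in (4.2) applies to the medium seen from $-n(\eta)$. The upper bounds in Proposition 4.1 hold for all starting points to the left of the interval, so they control the suprema defining $f_t$ and $\bar f_t$. ∎

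## 5 Phase transition: traps as interfaces

We now assume $\kappa>0$ and (1.2). We write $Q=Q_b$, $\lambda=\lambda(b)$, $\lambda'=\lambda'(b)$ and $\chi=\log(1/\rho)$. For $\alpha\in[0,b/2]$, let
$$g(\alpha)=\lambda'+\frac{\kappa}{b-\alpha}=\frac{\lambda-\alpha\lambda'}{b-\alpha}=\frac1v+\frac{\kappa\alpha}{b^2}+O(\alpha^2).$$
This will be the time needed per unit of distance when the available trap has eigenvalue $b-\alpha$. The term $\lambda'$ is spent travelling, and the term $\kappa/(b-\alpha)$ is spent waiting.

We use the scales
$$n_0=\lfloor vt\rfloor,\qquad r=\lfloor t/\log^{3/2}t\rfloor,\qquad \ell=\lfloor\log^3t\rfloor,\qquad \Delta=t/\log^{7/2}t.$$
A *window* is an interval $(y,y+\ell)$ with $y\in\mathbb Z$. "With high probability" means with $\mathbf P$-probability tending to $1$.

### 5.1 Estimates on the medium

For a bounded interval $I$, let $\mathcal E(I)=\mathcal E_1(I)<\mathcal E_2(I)<\cdots$ be the Dirichlet eigenvalues of $-\frac12\partial^2+b-\xi$ on $I$. Thus $\mathcal E(0,x)=b-\Lambda_x$.

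Let $L(I)$ be the length of the longest subinterval of $I$ on which $\xi=b$. The classical estimate for longest runs [GSW86] is
$$\sup_{x\ge1}\mathbf E\,\big|L(0,x)-\chi^{-1}\log x\big|<\infty.\tag{5.1}$$
The next two lemmas are proved in Appendix B.

**Lemma 5.1.** *We have $\lambda'<\infty$. With high probability, for all integers $-2vt\le x\le y\le2vt$,*
$$|Q(y)-Q(x)-\lambda(y-x)|\le t^{2/3},\qquad |E_x^bH_y-\lambda'(y-x)|\le t^{2/3},\qquad \operatorname{Var}_x^bH_y\le t\log t.$$

**Lemma 5.2.** *(a) There is $C_1$ such that, for every bounded interval $I$,*
$$\frac{\pi^2}{2(L(I)+C_1)^2}\le\mathcal E(I)\le\frac{\pi^2}{2L(I)^2}.$$

*(b) An interval $I$ with integer endpoints and length at least $\ell$ contains a window $I'$ with $\mathcal E(I')\le\mathcal E(I)+C\ell^{-2}$.*

*(c) For fixed $K$, with high probability, every $I\subset(-2vt,2vt)$ satisfies*
$$\sum_j\mathcal E_j(I)^{-2}\le t\log^{1/4}t,\qquad \#\{j:\mathcal E_j(I)\le K\log^{-2}t\}\le t^{1-c}.$$

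We now extend the Laplace transform of the passage times slightly below $b$.

**Lemma 5.3.** *Fix $K$. With high probability, uniformly over integers $0\le x\le y\le n_0$ and over $0\le\alpha\le\min\{K\log^{-2}t,\,(1-1/t)\mathcal E(-r,y)\}$,*
$$E_x\Big[e^{\int_0^{H_y}(\xi-b+\alpha)};\,H_y<H_{-r}\Big]\le\exp\big(-(b-\alpha)g(\alpha)(y-x)+o(\Delta)\big).$$

*Proof.* Let $\psi_\theta$ solve $\frac12\psi''+\xi\psi=\theta\psi$, with $\psi(-r)=0$ and $\psi'(-r)=1$. The left-hand side equals $\psi_{b-\alpha}(x)/\psi_{b-\alpha}(y)$.

The function $\theta\mapsto\psi_\theta(x)$ is entire of order $1/2$, with simple zeros at $b-\mathcal E_j(-r,x)$. Hadamard's factorization, used as in the Thouless formula, gives
$$\log\frac{\psi_{b-\alpha}(x)}{\psi_b(x)}=\sum_j\log\Big(1-\frac{\alpha}{\mathcal E_j(-r,x)}\Big).$$
The quantity $|\log(1-s)+s|$ is at most $s^2$ for $0\le s\le1/2$, and at most $\log t$ for $0\le s\le1-1/t$. By Lemma 5.2(c), the sum is therefore $-\alpha D(x)+o(\Delta)$, where $D(x)=\partial_\theta\log\psi_\theta(x)|_{\theta=b}$. The same holds at $y$.

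Next, we have
$$\frac{\psi_b(x)}{\psi_b(y)}\le e^{-(Q(y)-Q(x))},\qquad D(y)-D(x)=E_x^b[H_y\mid H_y<H_{-r}].$$
The spine has scale density $e^{-2Q}$, so $P_x^b(H_{-r}<H_y)\le n_0e^{2Q(1-r)}\le e^{-cr}$. Hence $D(y)-D(x)\le E_x^bH_y+1$, and Lemma 5.1 concludes the proof. ∎

We now place the interfaces. Choose integers $0=x_0<x_1<\dots<x_J=n_0-r$ such that
$$x_1\sim t/\log^{5/4}t,\qquad x_{j+1}\le(1+\log^{-1/4}t)\,x_j\ \ (1\le j<J),\qquad J\le\log^{1/3}t.$$
From now on, $n$ is any integer in $[n_0-r/2,n_0]$, and $x_{J+1}=n$. We set
$$\alpha_0=\mathcal E(0,\lfloor\sqrt t\rfloor),\qquad \alpha_j=\mathcal E(0,x_j)\ \ (1\le j\le J),\qquad \alpha_{J+1}=\alpha_J.$$
This sequence is non-increasing. By (5.1) and Lemma 5.2(a), all its terms are of order $\log^{-2}t$ with high probability. Moreover, $\alpha_1-\alpha_J=O_P(\log\log t/\log^3t)$.

By (5.1), with high probability,
$$L(-r,\ell)+C_1\le L(0,x_1),\qquad L(x_J-\ell,n_0+r)+C_1\le L(0,x_J).$$
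So a window in $(-r,\ell)$ has $\mathcal E\ge\alpha_1$, and a window in $(x_J-\ell,n_0+r)$ has $\mathcal E\ge\alpha_J$. Lemma 5.2(b) then gives
$$\mathcal E(-r,x_j)\ge\alpha_j-C\ell^{-2}\ \ (1\le j\le J),\qquad \mathcal E(-r,n_0+r)\ge\alpha_J-C\ell^{-2}.\tag{5.2}$$

Finally, define
$$T(n)=\frac nv+\frac\kappa{b^2}\int_1^{vt}\mathcal E(0,x)\,dx,\qquad \bar T(n)=\frac nv+\frac\kappa{b^2}\,vt\,\mathcal E(0,vt).$$
Uniformly in $n$, up to errors $o_P(t/\log^3t)$,
$$\sum_{j=0}^J(x_{j+1}-x_j)g(\alpha_{j+1})=T(n),\qquad \sum_{j=0}^J(x_{j+1}-x_j)g(\alpha_j)=T(n),\qquad ng(\alpha_J)=\bar T(n).\tag{5.3}$$
Indeed, linearizing $g$ costs $O(t/\log^4t)$. The parts outside $[x_1,x_J]$ cost $O(\sqrt t+(x_1+r)/\log^2t)$. On $[x_1,x_J]$, the two Riemann sums enclose the integral and differ by $O\big(t(\alpha_1-\alpha_J)/\log^{1/4}t\big)$. The last identity uses (5.2).

### 5.2 A frontier for the process

**Lemma 5.4.** *Fix $\epsilon>0$. With high probability, uniformly in $n$:*

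*(a) if $t\le T(n)-\epsilon t/\log^3t$, then $p_t(0,n)=o(1)$;*

*(b) if $t\le\bar T(n)-\epsilon t/\log^3t$, then $w_t(0,n)=o(1)$.*

*Proof.* We first discard long detours. Since $\xi\le b$, the paths that hit $-r$ and later hit $n$, before time $t$, contribute at most $e^{bt-Q(n)+Q(-r)}$ to the first moments. This is at most $e^{-cr}$, because $bt=\lambda vt$. Similarly, the paths that hit $n_0+r$ before time $t$ contribute at most $e^{bt-Q(n_0+r)}\le e^{-cr}$.

**(a)** Let $\alpha_j'=\alpha_j-\log^{-4}t$ and $\theta_j=b-\alpha_j'$. The sequence $(\theta_j)$ is non-decreasing. By (5.2), Lemma 5.3 applies on $[x_{j-1},x_j]$ with parameter $\alpha_j'$. We define the frontier by
$$t_j=\sum_{i=1}^j\big[(x_i-x_{i-1})g(\alpha_i')-\Delta\big],\qquad 0\le j\le J+1.$$
Consider a path that first beats the frontier at step $j$. That is, $d_i:=H_{x_i}-t_i\ge0$ for $i<j$, and $d_j<0$. Summation by parts, as in [Mal15, Appendix B], gives
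$$\sum_{i=1}^j\theta_i(d_i-d_{i-1})=\theta_jd_j-\sum_{i=1}^{j-1}(\theta_{i+1}-\theta_i)d_i\le0.$$
By (2.1), the mean number of such particles that have avoided $-r$ is at most
$$\prod_{i=1}^je^{\theta_i(t_i-t_{i-1})}E_{x_{i-1}}\Big[e^{\int_0^{H_{x_i}}(\xi-\theta_i)};\,H_{x_i}<H_{-r}\Big]\le e^{-b\Delta/2}.$$
We sum over $j$. As $J\Delta=o(t/\log^3t)$, (5.3) gives $t_{J+1}=T(n)+o_P(t/\log^3t)$. This proves (a).

**(b)** The Feynman–Kac semigroup killed outside $(-r,n_0+r)$ has $L^2$ norm at most $e^{\theta_Js}$ at time $s$, by (5.2). Smoothing over one unit of time shows that its total mass, from any starting point, is at most $C\sqrt t\,e^{\theta_Js}$. The Markov property at time $H_n$ now gives
$$w_t(0,n)\le2e^{-cr}+C\sqrt t\,e^{\theta_Jt}E_0\Big[e^{\int_0^{H_n}(\xi-\theta_J)};\,H_n<H_{-r}\Big].$$
We conclude by Lemma 5.3 and (5.3). ∎

### 5.3 Lower bound through a second moment computation

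**Lemma 5.5.** *Fix $\epsilon>0$. With high probability, uniformly in $n$:*

*(a) if $t\ge T(n)+\epsilon t/\log^3t$, then $p_t(0,n)=1-o(1)$;*

*(b) if $t\ge\bar T(n)+\epsilon t/\log^3t$, then $w_t(0,n)\ge1$.*

*Proof.* **Travelling.** Let $0\le y\le y'\le n_0$ be integers. By Lemma 5.1 and Kolmogorov's inequality, with $P_y^b$-probability at least $1/2$,
$$|H_k-\lambda'(k-y)|\le2t^{2/3}\quad\text{for all integers }k\in[y,y'].$$
On this event, $V_k-V_y=-\kappa(k-y)+O(t^{2/3})$. Since $\kappa>0$, this quantity is smallest at $k=y'$, up to $O(t^{2/3})$. Lemma 2.1, translated to $y$ and used with $\pi_k=1$, gives
$$\mathbb P_y\big(\tau_{y'}\le\lambda'(y'-y)+2t^{2/3}\big)\ge e^{-\kappa(y'-y)-Ct^{2/3}}.\tag{5.4}$$

**Waiting.** Let $I=(y,y+\ell)$ be a window with $\Lambda:=b-\mathcal E(I)\ge b/2$. Let $\phi$ be its principal eigenfunction, normalized so that $\max\phi=\phi(y^*)=1$. Start the process from $y^*$, and let $Z_s$ be $e^{-\Lambda s}$ times the sum of $\phi$ over the particles that have stayed in $I$ until time $s$.

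Then $\mathbb EZ_s=1$. Since $\phi^2\le\phi$, we also have
$$\mathbb EZ_s^2\le1+2b\int_0^\infty e^{-\Lambda u}du\le5.$$
So, with probability at least $1/20$, there are at least $e^{\Lambda s}/2$ particles in $I$ at time $s$.

A Brownian motion goes from any point of $\bar I$ to any other within one unit of time with probability at least $e^{-C\ell^2}$. We send one particle from $y$ to $y^*$, and wait for a time $s=(\kappa(y'-y)+C't^{2/3})/\Lambda$ with $C'$ large. Each particle in $I$ then tries, independently, to return to $y$ and realize (5.4). We obtain
$$\mathbb P_y\big(\tau_{y'}\le(y'-y)g(\mathcal E(I))+t^{3/4}\big)\ge e^{-C\ell^2}.\tag{5.5}$$

**(a)** For $1\le j\le J$, let $I_j=(y_j,y_j+\ell)$ be the leftmost window minimizing $\mathcal E$ in $(0,x_j)$. Define $I_0$ in the same way in $(0,\lfloor\sqrt t\rfloor)$, and set $y_{J+1}=n$.

The $y_j$ are non-decreasing, and $y_j\le x_j$ for $j\ge1$. The numbers $G_j=g(\mathcal E(I_j))$ are non-increasing, and $G_j\le g(\alpha_j)+C\ell^{-2}$ by Lemma 5.2(b).

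The initial particle reaches $y_0$ within time $\sqrt t$ with probability at least $e^{-C\sqrt t}$. We then apply (5.5) successively from $y_j$ to $y_{j+1}$. With probability at least $e^{-C\sqrt t}$,
$$\tau_n\le\sum_{j=0}^J(y_{j+1}-y_j)G_j+O(Jt^{3/4})\le\sum_{j=0}^J(x_{j+1}-x_j)G_j+O(Jt^{3/4}).$$
The second inequality follows by summation by parts. By (5.3), the right-hand side is $T(n)+o_P(t/\log^3t)$. Lemma 2.2, with $s$ of order $\sqrt t$, gives (a).

**(b)** In the Feynman–Kac formula for $w_t(0,n)$, we keep the paths that do the following, in order:

1. travel from $0$ to $y_J$ within the time allowed in (5.4);
2. reach the point $y^*$ of $I_J$ within one unit of time;
3. stay in $I_J$ for a time $s$;
4. return to $y_J$ within one unit of time;
5. travel to $n$ within the time allowed in (5.4);
6. lie above $n$ at time $t$.

By (2.1), the bound (5.4) is also a lower bound on the weights of steps 1 and 5. Step 3 has weight at least $e^{(b-\mathcal E(I_J))s}$, and step 6 has weight at least $1/2$. Therefore, if $t\ge\lambda'n+s+5t^{2/3}$,
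$$w_t(0,n)\ge\exp\big((b-\mathcal E(I_J))s-\kappa n-Ct^{2/3}\big).$$
It follows that $w_t(0,n)\ge1$ as soon as $t\ge nG_J+t^{3/4}$. We conclude by (5.3). ∎

### 5.4 Proof of Theorem 1.2

The functions $T$ and $\bar T$ are affine with slope $1/v$. With high probability, the solutions of $T(n)=t$ and $\bar T(n)=t$ lie below $vt$, at a distance of order $t/\log^2t=o(r)$. Lemmas 5.4 and 5.5 thus give the two expansions.

Let $\bar\alpha=\pi^2\chi^2/(2\log^2t)$. By Lemma 5.2(a), with high probability, for all $x\in[\sqrt t,vt]$,
$$|\mathcal E(0,x)-\bar\alpha|\le C\,\frac{1+|L(0,x)-\chi^{-1}\log t|}{\log^3t}.$$
Together with (5.1), this proves item 1 and the upper bound in item 2.

For the lower bound in item 2, fix $\epsilon>0$ and note that
$$\int_1^{vt}(\Lambda_{vt}-\Lambda_x)\,dx\ge(\epsilon vt-1)(\Lambda_{vt}-\Lambda_{\epsilon vt}).$$
The right-hand side is at least $c\epsilon t/\log^3t$ when $L(0,\epsilon vt)+C_1+1\le L(0,vt)\le C\log t$. By (5.1), the probability of this event tends to $1$ as $t\to\infty$ and then $\epsilon\to0$.

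For item 3, let $Y_t=(M_t-vt+c_*t/\log^2t)\log^3t/t$, which is tight. Fix $K$, and consider the event $L(vt/4+1,vt/2)\ge\chi^{-1}\log t+K$. Its probability is bounded below as $t\to\infty$. On it, $\mathcal E(0,x)\le\bar\alpha-cK/\log^3t$ for all $x\ge vt/2$. Moreover,
$$\int_1^{vt/2}(\mathcal E(0,x)-\bar\alpha)\,dx\le\int_1^{vt/2}\big(\mathcal E(0,x\wedge vt/4)-\bar\alpha\big)\,dx.$$
The right-hand side is $O_P(t/\log^3t)$ and is independent of the event.

It follows that $\liminf_t P(Y_t>K')>0$ for every $K'$, under the joint law. A tight family with this property cannot be asymptotically deterministic. ∎

**Remark 5.6.** Let $q_0=\sqrt{2(b-a)}$. By (1.1), $\lambda(b)\le q_0$ and $\lambda'(b)\ge1/q_0$, so $\kappa\le(b-2a)/q_0$. Hence Theorem 1.1 applies whenever $b<2a$.

If $\xi_1\in\{a,b\}$ and $\rho\to0$, then $\kappa\to(b-2a)/q_0$, by dominated convergence in (B.1) below. Hence Theorem 1.2 applies when $b>2a$ and $\rho$ is small.

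## A Proofs of the random walk estimates

### A.1 Proof of Lemma 3.1

The drift of the spine lies between two positive constants. Comparison with Brownian motions with constant drift gives the exponential moments. It also shows that the time to cross a cell is smaller than $1$, and larger than $2$, each with probability at least $c$. This bounds the variance from below.

The quantities $\zeta_j$ and $\operatorname{Var}X_j$ are smooth functions of
$$I_i=E_{j-1}\Big[H_j^i\,e^{\int_0^{H_j}(\xi-\theta)}\Big],\qquad i=0,1,2.$$
These are bounded, and $I_0\ge c$. Since $\theta>b$, the paths that reach $j-l$ contribute at most $Ce^{-cl}$, and each $I_i$ is continuous in $\xi$ for the uniform norm.

Differentiating in $\theta$, we find $\zeta_1=\theta\partial_\theta Q_\theta(1)-Q_\theta(1)$ and $\operatorname{Var}X_1=-\theta^2\partial_\theta^2Q_\theta(1)$. This gives the two means.

The series $\sum_{j\ge1}\mathbf E[\zeta_j\mid\xi_i,i\le0]$ converges uniformly. So $\zeta_1+\dots+\zeta_k$ is the sum of a uniformly bounded term and a martingale with stationary increments, whose variance is $\varsigma^2<\infty$. If $\varsigma=0$, these partial sums are thus uniformly bounded.

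However, in a constant medium $\xi\equiv d$, we have $\zeta_j=(2d-\theta)/\sqrt{2(\theta-d)}$. This is non-zero for at least one $d\in\{a,b\}$. With positive probability, $\xi_1,\dots,\xi_k$ are all close to this $d$, and then $|\zeta_1+\dots+\zeta_k|\ge ck-C$. This is a contradiction. ∎

### A.2 Proof of Lemma 3.2

We use two strong approximation theorems. The first is a special case of the result of Berkes, Liu and Wu.

**Theorem B** ([BLW14]). *Let $Y_j=F(\xi_j,\xi_{j-1},\dots)$ be bounded and centred, and suppose that modifying $\xi_{j-l}$ changes $Y_j$ by at most $Ce^{-cl}$. Let $s^2$ be the asymptotic variance. On an extended probability space, there is a Brownian motion $\omega$ such that $Y_1+\dots+Y_k=s\,\omega_k+O(k^{1/3})$ almost surely.*

This also applies to the sequences of Lemma 3.1 read backwards. Indeed, write such a sequence as a series over $l$ of centred functions of $l$ consecutive cells, each bounded by $Ce^{-cl}$. Shifting the $l$-th term by $l$ puts the sequence in the required form, and changes its partial sums by $O(1)$.

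**Theorem C** (Sakhanenko [Sak84]). *Let $Y_1,\dots,Y_N$ be independent and centred, with $\eta E[|Y_j|^3e^{\eta|Y_j|}]\le\operatorname{Var}Y_j$ for some $\eta>0$. They can be coupled with independent centred Gaussian variables $Y_j'$ with the same variances, so that, for an absolute constant $c$,*
$$E\exp\Big(c\eta\max_{k\le N}\Big|\sum_{j\le k}(Y_j-Y_j')\Big|\Big)\le1+\eta\Big(\sum_j\operatorname{Var}Y_j\Big)^{1/2}.$$

Let $U$ be the forward or the backward walk at $0$. By Theorem B, almost surely,
$$EU_k=\varsigma\omega_k+O(k^{1/3}),\qquad \operatorname{Var}U_k=\sigma^2k+O(k^{2/3}).$$

**The first $m$ steps.** Split them into the blocks $((i-1)^{40},i^{40}]$, for $i\le\sqrt{\log N}$. Consider the event that, in block $i$, the centred walk gains at least $ci^{19.5}$ and never falls more than $Ci^{19.5}$ below its value at the start of the block. By the Paley–Zygmund and Kolmogorov inequalities, it has probability at least $c$.

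If this happens in every block, then $U_k-EU_k\ge ci^{20.5}-Ci^{19.5}$ in block $i$, whereas $|EU_k|=O(i^{20.4})$. Hence, almost surely for large $N$,
$$P\Big(\min_{k\le m}U_k\ge-\epsilon\log N,\ \sqrt m\le U_m\le m^2/2\Big)\ge\tfrac12c^{\sqrt{\log N}}=N^{-o(1)}.\tag{A.1}$$

**Brownian approximation.** By Theorem C, we can couple $U_k-EU_k$ with a Brownian motion evaluated at time $\operatorname{Var}U_k$, with error at most $\log^2N$, outside an event of negligible probability. Replacing that time by $\sigma^2s$, with $|s-k|\le1$, costs $O(s^{1/3}\log N)$ outside another such event. For $s\ge m$, the total error is at most $s^{2/5}$.

Let $N'=N-m$ and $S_s=\sigma B_s+\varsigma(\omega_{m+s}-\omega_m)$, where $B$ is a standard Brownian motion independent of the medium. We have obtained a coupling in which, outside an event of negligible probability,
$$|U_k-U_m-S_s|\le2m^{2/5}+2s^{2/5}\quad\text{for }s\le N',\ k\in[m,N],\ |k-m-s|\le1.\tag{A.2}$$

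Let $G(s)=3((1+s)^{2/5}-1)$. Let $h\ge1$ satisfy $\log h=o(\log N)$, and let $J\subset(0,\infty)$ be a fixed open interval. We claim that, in probability and for either sign,
$$P\Big(h+S_s\pm G(s)\ge0\ \ \forall s\le N',\ \ \frac{S_{N'}\pm G(N')}{\sqrt{N'}}\in J\,\Big|\,\omega\Big)=N^{-\gamma+o(1)}.\tag{A.3}$$
Without $G$, this is Theorem A at time $N'/h^2$, by Brownian scaling.

Since $\int_0^\infty(G')^2<\infty$, the Cameron–Martin formula and Hölder's inequality compare the probabilities with and without $G$. For every $p>1$, each is at most $C_p$ times the other raised to the power $1/p$. This proves (A.3).

**Conclusion.** Under (A.2), $\mathcal U$ implies the event in (A.3) with the sign $+$, $h=2m^2$ and $J=(0,\infty)$. So $P(\mathcal U)\le N^{-\gamma+o(1)}$.

Conversely, take the sign $-$, $h=\sqrt m/2$ and $J=(K+1,K+2)$. Under (A.2), the event in (A.3) implies
$$\min_{m\le k\le N}(U_k-U_m)\ge-\tfrac23\sqrt m,\qquad \frac{U_N-U_m}{\sqrt N}\in[K+\tfrac12,K+\tfrac52].$$
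This last event is independent of the one in (A.1), and together they imply $\mathcal W$. So $P(\mathcal W)\ge N^{-\gamma-o(1)}$. ∎

## B Proofs of the estimates on traps

A cell $(k-1,k]$ is an *obstacle* if $\xi_k\ne b$, in which case $b-\xi_k\ge\delta$.

### B.1 Proof of Lemma 5.1

Write $q=q_b\ge0$. On an obstacle, $q'\ge2\delta-q^2$ by (1.1). So $Q$ increases by at least $c$ across each obstacle. Consequently, the moments of $e^{-(Q(y)-Q(x))}$ decay exponentially in $y-x$.

The Green function of the spine gives
$$\mu_k:=E_{k-1}^bH_k=2\int_{k-1}^k\int_{-\infty}^ye^{-2(Q(y)-Q(x))}\,dx\,dy.\tag{B.1}$$
So $\mu_k$ has moments of all orders. By monotone convergence, $\lambda'=\mathbf E\mu_1<\infty$.

Kac's formula expresses $E_{k-1}^bH_k^2$ by the same integral, with the extra factor $2E_x^bH_k$. By the Cauchy–Schwarz inequality, it has finite $\mathbf P$-mean. The bound on the variance follows from Markov's inequality.

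Now resample the cells to the left of $k-l$, and let $\tilde q$ be the new solution. On $(k-l,k)$, we have $(q-\tilde q)'=-(q+\tilde q)(q-\tilde q)$. So $|q-\tilde q|$ is multiplied by at most $e^{-c}$ across each obstacle.

Splitting the inner integral in (B.1) at $k-l/2$, we see that $Q(k)-Q(k-1)$ and $\mu_k$ change by at most $Ce^{-cl}$ in $L^2(\mathbf P)$. Both stationary sequences thus have summable covariances. By the Rademacher–Menshov inequality, the maxima of their centred partial sums over $[-2vt,2vt]$ have second moment $O(t\log^2t)$. This gives the first two bounds. ∎

### B.2 Proof of Lemma 5.2

**(a)** The upper bound follows by restricting to the longest run of $b$'s. For the lower bound, enlarge $I$ so that it has integer endpoints, and declare all cells outside $I$ to be obstacles. Impose Neumann conditions at the midpoint of every obstacle, and lower the potential $b-\xi$ to $\delta$ on the obstacles. These operations can only decrease the eigenvalues.

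Each piece consists of a run of some length $L\ge0$ and two half obstacles. Write its lowest eigenvalue as $k^2/2$. If $k^2\le\delta$, matching the eigenfunction at the end of the run gives
$$k\tan(kL/2)=k'\tanh(k'/2)\ge c,\qquad k'=\sqrt{2\delta-k^2}.$$
Hence $\pi/2-kL/2\le k/c$, that is, $k\ge\pi/(L+C_1)$. The same bound holds when $k^2>\delta$, if $C_1$ is large enough.

**(b)** Let $\phi$ be the principal eigenfunction of $I$, and $l=\ell-1$. Set $h_y(x)=\cos(\pi(x-y)/l)\mathbf 1_{|x-y|\le l/2}$. The energy of $\phi h_y$ is
$$\mathcal E(I)\int\phi^2h_y^2+\frac12\int\phi^2(h_y')^2.$$
Integrating over $y$, we find some $y$ for which the Rayleigh quotient is at most $\mathcal E(I)+\pi^2/(2l^2)$. The support of $\phi h_y$ is contained in a window of $I$.

**(c)** By domain monotonicity, it is enough to consider $I=(-2vt,2vt)$. We use the pieces from (a). By (a) and comparison with the free Neumann Laplacian, the $j$-th eigenvalue of a piece with run length $L$ is at least $cj^2/(L+1)^2$.

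Such a piece contributes at most $C(L+1)^4$ to the sum. It contributes at most $C(L+1)\mathbf 1_{L\ge c\log t}$ to the count, where the constants depend on $K$. Run lengths are geometric, so the two totals have means $O(t)$ and $O(t^{1-c})$. Markov's inequality ends the proof. ∎
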